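\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\girth}{\mathsf{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tv}[1]{\left\lVert #1\right\rVert_{\mathsf{TV}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Strong Spatial Mixing with $\Delta+1$ Colors\\ on Trees and Large-Girth Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
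\maketitle

\begin{abstract}
A folklore conjecture asserts that uniformly random proper $q$-colorings of trees of maximum degree $\Delta$ have strong spatial mixing (SSM) as soon as $q\ge\Delta+1$. Chen, Liu, Mani and Moitra proved this for $q\ge \Delta+3$. We prove the conjecture and extend it beyond trees.
\begin{itemize}
\item[(1)] For all $q\ge\Delta+1$, colorings of trees satisfy SSM, and the effect of a disagreement at distance $K$ is at most $4\exp(-(q-\Delta)K/(60q))$.
\item[(2)] For all $q\ge\Delta+1$, SSM also holds on every graph of maximum degree $\Delta$ and girth at least $C_0\Delta^2\log^2\Delta$, where $C_0$ is an absolute constant.
\item[(3)] On these graphs the number of $q$-colorings has an FPTAS for $q\ge\Delta+1$, and the Glauber dynamics mixes in $O(n\log n)$ steps for $q\ge\Delta+2$.
\end{itemize}
The thresholds for SSM and for the Glauber dynamics are best possible. The same proof covers the antiferromagnetic Potts model whenever $q\ge(1-\beta)(\Delta+1)$.
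\end{abstract}

\section{Introduction}

A graph of maximum degree $\Delta$ can be colored greedily with $\Delta+1$ colors. This number of colors is also expected to suffice for approximately counting the proper colorings. The expectation rests on a structural prediction: from $\Delta+1$ colors on, the color of a vertex in a random coloring should be almost unaffected by distant vertices, whatever has been fixed nearby. The standard way to make this precise is the following.

\begin{defn}[Strong spatial mixing]
Let $\mu$ be a distribution on $q$-colorings of a finite graph $G=(V,E)$. For a partial coloring $\tau$, let $\mu_v^\tau$ be the conditional law of the color of $v$. Then $\mu$ has \emph{strong spatial mixing (SSM)} with constant $C$ and rate $\rho<1$ if
\[
\tv{\mu_v^\tau-\mu_v^{\tau'}}\le C\rho^K
\]
for all $\Lambda\subseteq V$, all $v\notin\Lambda$ and all $\tau,\tau':\Lambda\to[q]$ of positive probability. Here $K$ is the distance from $v$ to $\{w\in\Lambda:\tau(w)\ne\tau'(w)\}$.
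\end{defn}

Measuring $K$ to all of $\Lambda$ gives \emph{weak} spatial mixing, which Jonasson \cite{Jon02} established on regular trees for $q\ge\Delta+1$. With $2\le q\le\Delta$ colors both properties fail on trees \cite{BW02}. Indeed, color the complete $(q-1)$-ary tree so that each internal vertex sees all the other colors on its children; then the leaves determine the root. This suggests the following conjecture, recorded as Conjecture~1.2 in \cite{CLMM23}.

\begin{conj}[Folklore]\label{conj:main}
If $q\ge\Delta+1$, then uniformly random proper $q$-colorings have SSM on all trees of maximum degree $\Delta$, with a constant and a rate that do not depend on the tree.
\end{conj}

Ge and \v{S}tefankovi\v{c} \cite{GS11} settled the case of four colors on the binary tree. For general $\Delta$, SSM on trees was shown for about $1.76\Delta$ colors \cite{GS11,GKM15}, and then for about $1.59\Delta$ colors by Efthymiou, Galanis, Hayes, \v{S}tefankovi\v{c} and Vigoda \cite{EGHSV19}. Chen, Liu, Mani and Moitra \cite{CLMM23} reached $q\ge\Delta+3$, which to our knowledge has remained the best bound. Our first result proves Conjecture~\ref{conj:main}.

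\begin{thm}\label{thm:tree}
Let $q\ge\Delta+1$. On every tree of maximum degree at most $\Delta$, the uniform distribution on proper $q$-colorings has SSM with constant $4$ and rate $\exp\bigl(-\frac{q-\Delta}{60q}\bigr)$. For list colorings with $|\mathcal L_v|\ge\deg(v)+1$ at every vertex $v$, SSM holds with constant $4$ and rate $\exp\bigl(-\frac1{60(\Delta+1)}\bigr)$.
\end{thm}

For $\Delta\ge3$ and $q\le2\Delta$, the exponent is optimal up to a constant factor (Remark~\ref{rem:rate}). The proof is short, needs no computer verification, and treats all degrees at once.

The last section of \cite{CLMM23} asks whether SSM can also be proved on graphs of large girth when $q\ge\Delta+3$. Our second result answers this question, again at the optimal threshold.

\begin{thm}\label{thm:girth}
There is an absolute constant $C_0$ with the following property. Let $\Delta\ge3$ and $q\ge\Delta+1$. On every graph of maximum degree at most $\Delta$ and girth at least $C_0\Delta^2\log^2\Delta$, the uniform distribution on proper $q$-colorings has SSM, with a constant and a rate that depend only on $\Delta$. The same holds for list colorings with $|\mathcal L_v|\ge\deg(v)+1$.
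\end{thm}

\subsection{Algorithmic applications for counting and sampling}

The Glauber dynamics repeatedly picks a random vertex and resamples its color given all the others. Jerrum \cite{Jer95} proved that it mixes rapidly for $q>2\Delta$, and it is conjectured to do so for all $q\ge\Delta+2$.

The multiplicative constant has recently come down considerably for large $\Delta$. On general graphs, Yang \cite{Yan26} handles $q\ge(1+1/e+\eps)\Delta$, and a further improvement to $1.1555\Delta$ by Shao and Shi is reported in \cite{LLY26}. Under mild girth assumptions, $(1+\eps)\Delta$ colors are enough \cite{JMV26,CL26}. These results need a surplus of colors that grows with $\Delta$. With a constant surplus and girth large in terms of $\Delta$, the known bound is $q\ge\Delta+3$. It holds both for the Glauber dynamics \cite{CLMM23} and for a deterministic fully polynomial-time approximation scheme (FPTAS) \cite{CFGZZ24}.

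\begin{thm}\label{thm:alg}
Fix $\Delta\ge3$ and $q$, and consider $n$-vertex graphs of maximum degree at most $\Delta$ and girth at least $C_0\Delta^2\log^2\Delta$.
\begin{enumerate}
\item If $q\ge\Delta+1$, the number of proper $q$-colorings has an FPTAS.
\item If $q\ge\Delta+2$, the Glauber dynamics mixes in $O_{\Delta,q}(n\log n)$ steps.
\end{enumerate}
\end{thm}

The second part fails for $q=\Delta+1$ at every girth. The clique $K_{\Delta+1}$ has finite covers of arbitrarily large girth, and a coloring lifted from the clique admits no Glauber move. Table~\ref{tab} collects the comparisons.

\begin{table}[t]
\centering
\begin{tabular}{|l|l|l|}
\hline
 & Earlier & This paper\\
\hline
SSM on trees & $q\ge\Delta+3$ \cite{CLMM23} & $q\ge\Delta+1$ (optimal)\\
SSM, large girth & asked in \cite{CLMM23} for $q\ge\Delta+3$ & $q\ge\Delta+1$ (optimal)\\
Glauber dynamics, large girth & $q\ge\Delta+3$ \cite{CLMM23} & $q\ge\Delta+2$ (optimal)\\
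FPTAS, large girth & $q\ge\Delta+3$ \cite{CFGZZ24} & $q\ge\Delta+1$\\
\hline
\end{tabular}
\caption{Results for colorings with a constant surplus of colors.}\label{tab}
\end{table}

\subsection{Strong spatial mixing for the Potts model}

The antiferromagnetic Potts model with parameter $\beta\in[0,1)$ gives each assignment $V\to[q]$ a factor $\beta$ for every monochromatic edge. Proper colorings are the case $\beta=0$. For $\beta>0$, Wu, Xu and Yang \cite{WXY26} recently proved that the Gibbs measure on the $\Delta$-regular tree is unique exactly when $q\ge(1-\beta)\Delta$.

Less is known for arbitrary trees and pinnings when $q\ge3$. Weak spatial mixing was proved in \cite{CLMM23} for $q\ge(1-\beta)(\Delta+5)+1$. Bencs, Berrekkal and Regts \cite{BBR23} proved SSM for $1-\beta\le\frac q\Delta(1-\frac{\kappa}{\Delta})$, provided that $\Delta\ge\frac{e-1/2}{e-1}q$. Their constant $\kappa$ tends to $5e^2/2$ as $\Delta\to\infty$. We improve both results.

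\begin{thm}\label{thm:potts}
Let $\Delta\ge3$, $\beta\in[0,1)$ and $q\ge(1-\beta)(\Delta+1)$. On every tree of maximum degree at most $\Delta$, the antiferromagnetic Potts model has SSM with constant $4$ and rate $\exp\bigl(-\frac{q-(1-\beta)\Delta}{60q}\bigr)$. It also has SSM on the graphs of Theorem~\ref{thm:girth}. For fixed $\Delta$, $q$ and $\beta>0$, its partition function on these graphs has an FPTAS, and its Glauber dynamics mixes in $O(n\log n)$ steps.
\end{thm}

This is sharp at $\beta=0$. For $\beta>0$ it stops short of the uniqueness threshold by an additive $1-\beta$ in $q$.

\subsection{Organization of the paper}

Section~\ref{sec:outline} explains the ideas and their origins. Section~\ref{sec:prelim} introduces one class of instances that contains all the models above. The contraction estimate is proved in Section~\ref{sec:contraction} and turned into SSM on trees in Section~\ref{sec:decay}. Section~\ref{sec:girth} treats graphs of large girth and the algorithms, and Section~\ref{sec:conclusion} lists open problems. The elementary inequalities that we need are proved in Appendix~\ref{app}.

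\section{Proof outline}\label{sec:outline}

We describe the argument for colorings.

\subsection{Contraction on trees}

The marginal of a vertex in its own subtree is $p(c)=t(c)/Z$. Here $t(c)=\prod_i(1-p_i(c))$ for each color $c$ in its list, the product runs over its children, and $Z$ is the normalizing constant. We bound the derivative of this recursion in a weighted $L^2$ norm.

This framework comes from earlier work. An $L^2$ analysis appears in \cite{EGHSV19}. Chen, Liu, Mani and Moitra \cite{CLMM23} combined it with a potential of Lu and Yin \cite{LY13}, a color-by-color use of Cauchy--Schwarz, and vertex weights that amortize the effect of concentrated marginals. Our norm and our weights are variants of theirs. Weights that depend on the normalizing constant are used in \cite{BBR23}. Two changes bring the method to the threshold.

First, we do not replace $Z$ by a worst-case estimate. We give each vertex a weight $\omega(b)$ determined by its actual value of $b=1/Z$. If the list has $\gamma$ more colors than the vertex has children, then the tangent to $e^{-x}$ at $x=1$ gives
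\[
\sum_i\omega(b_i)\le eZ-2\gamma .
\]
The degree and the list size have disappeared. Every gain and every loss is now a function of the single number $b\le1/2$.

Second, we do not maximize the different factors over colors separately. The norm is expensive on colors with $t(c)$ close to $1$. The Cauchy--Schwarz step loses nothing only when $t(c)=1/e$. So the expensive colors have room to spare. Centering the perturbation mixes the colors, but completing a square preserves this room color by color.

The outcome is that one step multiplies the squared norm by at most
\[
\frac{1-2\gamma b/e}{1-23b/16}.
\]
With $\Delta+1$ colors, every non-root vertex has $\gamma\ge2$. The factor is then less than one, because $4/e>23/16$.

\subsection{From trees to large-girth graphs}

We allow each vertex to weight its colors by numbers in $[0,1]$. The resulting class of instances is closed under pinning, and it is convex. We can therefore move continuously from one boundary condition to another within the class. Along the way, the derivative of a marginal is a covariance between the vertex and the boundary.

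On a graph of large girth, we bound this covariance with the local coupling of \cite{CLMM23}. We run that coupling with a Hamming distance that grows exponentially away from the initial disagreement. It is known that such couplings imply decay of total influence \cite{CFGZZ24}. Having the decay throughout a convex class is what gives SSM.

\section{Preliminaries}\label{sec:prelim}

All graphs are finite and simple. We write $S(r,K)$ and $B(r,K)$ for the sets of vertices at distance exactly $K$ and at most $K$ from $r$. Throughout, we fix $q$, $\Delta$, a number $\theta=1-\beta\in(0,1]$, and a real \emph{slack} $s\ge1$. Put
\begin{equation}\label{eq:delta}
\delta=\frac{s}{30(\Delta+s)},\qquad \rho=\sqrt{1-\delta}.
\end{equation}
Then $\frac1{30(\Delta+1)}\le\delta\le\frac1{30}$ and $\rho\le e^{-\delta/2}$.

\subsection{Admissible instances}

An \emph{instance} $(G,\lambda)$ is a graph $G=(V,E)$ with a \emph{field} $\lambda_v:[q]\to[0,1]$ at every vertex. Its Gibbs distribution is
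\[
\mu(\sigma)\propto\prod_{v\in V}\lambda_v(\sigma_v)\prod_{vw\in E}\bigl(1-\theta\ind\{\sigma_v=\sigma_w\}\bigr),\qquad\sigma\in[q]^V.
\]

\begin{defn}
An instance is \emph{admissible} if $G$ has maximum degree at most $\Delta$ and
\[
\sum_{c\in[q]}\lambda_v(c)\ge\theta(\deg(v)+s)\qquad\text{for all }v\in V.
\]
\end{defn}

The Potts model is the case $\lambda\equiv1$, and it is admissible with $s=q/\theta-\Delta$ when $q\ge\theta(\Delta+1)$. List colorings with $|\mathcal L_v|\ge\deg(v)+1$ are the case $\theta=1$, $\lambda_v=\ind_{\mathcal L_v}$, $s=1$.

A \emph{pinning} is an arbitrary map $\tau:\Lambda\to[q]$ with $\Lambda\subseteq V$. It defines an instance on $G-\Lambda$ with fields
\[
\lambda_v^\tau(c)=\lambda_v(c)\prod_{w\in\Lambda,\ w\sim v}\bigl(1-\theta\ind\{\tau(w)=c\}\bigr).
\]
Each pinned neighbor lowers $\sum_c\lambda_v(c)$ by at most $\theta$ and lowers the degree of $v$ by one. Hence \emph{pinning preserves admissibility}. In particular, after any pinning every remaining vertex has a color with positive field. Coloring the vertices one at a time therefore produces a configuration of positive weight, so all the Gibbs distributions are well defined.

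We write $\mu^\tau$ for the Gibbs distribution of the pinned instance, and $\mu^{\tau,r\gets a}$ when $r$ is additionally pinned to $a$. If $\tau$ has positive probability, then $\mu^\tau$ is the usual conditional law.

Admissibility is also preserved by each of the following operations:
\begin{itemize}
\item taking a convex combination of two families of fields;
\item replacing a field by the constant $1$;
\item scaling $\lambda_v$ down until its sum is exactly $\theta(\deg(v)+s)$, which does not change $\mu$.
\end{itemize}

\subsection{Tree recursion and marginal bounds}

Let $(T,\lambda)$ be an admissible instance on a tree rooted at $r$. For a vertex $v$, let $T_v$ be its subtree and $d_v$ its number of children. Sums and products over $i$ always run over the children of $v$. Let $p_v$ be the marginal of $v$ in the instance $(T_v,\lambda)$, and define
\[
u_v=\theta p_v,\qquad t_v(c)=\lambda_v(c)\prod_i(1-u_i(c)),\qquad Z_v=\frac1\theta\sum_ct_v(c),\qquad b_v=\frac1{Z_v}.
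\]
Summing out the subtrees of the children shows that $p_v\propto t_v$. This is the tree recursion, which we write as
\begin{equation}\label{eq:rec}
u_v(c)=b_v\,t_v(c),\qquad 0\le t_v(c)\le1.
\end{equation}
Define $\gamma_v$ by $\sum_c\lambda_v(c)=\theta(d_v+\gamma_v)$. Then $\gamma_r\ge s$, and $\gamma_v\ge s+1$ for $v\ne r$.

\begin{lem}\label{lem:marg}
Every vertex satisfies $\gamma_v\le Z_v\le d_v+\gamma_v$. If $v\ne r$, then
\[
u_v(c)\le b_v\le\frac1{s+1}\le\frac12\quad\text{for all }c,\qquad\text{and}\qquad(\gamma_v-1)b_v\ge30\delta.
\]
\end{lem}

\begin{proof}
The upper bound on $Z_v$ follows from $t_v\le\lambda_v$. For the lower bound, we have $t_v(c)\ge\lambda_v(c)-\sum_iu_i(c)$, and each $u_i$ has total mass $\theta$. The bound on $u_v$ now follows from \eqref{eq:rec}. Finally, if $v\ne r$ then $\deg(v)=d_v+1$, so
\[
(\gamma_v-1)b_v\ge\frac{\gamma_v-1}{\deg(v)+\gamma_v-1}\ge\frac s{\Delta+s}.\qedhere
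\]
\end{proof}

\subsection{The recursion for influences}\label{sec:infl}

Fix $K\ge1$ and a function $F_w:[q]\to\R$ for each $w\in S(r,K)$. For such $w$ put $h_w=F_w$. For a vertex $v$ of depth less than $K$, let $h_v(c)$ be the expectation of
\[
\sum_{w\in T_v\cap S(r,K)}F_w(\sigma_w)
\]
in the instance $(T_v,\lambda)$ with $v$ pinned to $c$. In both cases, center $h_v$ by setting $g_v=h_v-\E_{p_v}h_v$.

Let $v$ have depth less than $K$. When $v$ is pinned to $c$, its child $i$ takes color $a$ with probability $p_i(a)(1-\theta\ind\{a=c\})/(1-u_i(c))$. Averaging $h_i$ against this law gives
\begin{equation}\label{eq:h}
h_v(c)=\sum_i\E_{p_i}h_i-\sum_iy_i(c),\qquad\text{where}\quad y_i(c)=\frac{u_i(c)\,g_i(c)}{1-u_i(c)}.
\end{equation}

\section{Contraction on trees}\label{sec:contraction}

We keep the setting of Section~\ref{sec:infl}. The argument uses three functions:
\[
f(x)=\frac{1-x/2}{(1-x)^2},\qquad\omega(b)=1-\frac b{2(1-b)},\qquad\psi(t)=e\,t\ln\frac1t .
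\]
For a non-root vertex $v$ of depth at most $K$, define its \emph{energy} and its \emph{weight} by
\[
\En_v=\sum_cp_v(c)\,f(u_v(c))\,g_v(c)^2,\qquad\omega_v=\omega(b_v).
\]
Our goal is the following estimate. A maximum over an empty set is taken to be $0$.

\begin{prop}[One-step contraction]\label{prop:contract}
Let $v$ have depth less than $K$, and let $M=\max_i\En_i/\omega_i$. If $v\ne r$, then
\[
\En_v/\omega_v\le(1-\delta)M.
\]
If $v=r$, then $\Var_{p_r}(h_r)\le M$.
\end{prop}

We need the following facts about $f$, $\omega$ and $\psi$. They are proved in Appendix~\ref{app}.

\begin{lem}\label{lem:scalar}
Let $0<b\le1/2$, $0\le x\le b$ and $0<t\le1$. Then:
\begin{enumerate}
\item[(a)] $1\le f(x)\le3$, $\ \frac12\le\omega(b)\le1$, and $0\le\psi(t)\le1$;
\item[(b)] $\dfrac x{1-x/2}\le-\ln(1-x)\le x\,(2-\omega(b))$;
\item[(c)] $\bigl(1-\frac78b\bigr)f(bt)\le2-\psi(t)$;
\item[(d)] $\bigl(1-\frac78b\bigr)\omega(b)\ge1-\frac{23}{16}b$.
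\end{enumerate}
\end{lem}

For the rest of this section, fix a vertex $v$ of depth less than $K$, possibly the root. We drop the subscript $v$ from $\lambda,p,t,g,Z,b,d,\gamma$. Put
\[
\ell(c)=-\sum_i\ln(1-u_i(c))\ge0,\qquad\text{so that}\qquad t(c)=\lambda(c)e^{-\ell(c)}.
\]
Sums weighted by $p$ run over the colors with $p(c)>0$, which are those with $t(c)>0$.

\subsection{The total weight of the children}

\begin{lem}\label{lem:weights}
We have $\sum_i\omega_i\le eZ-2\gamma$.
\end{lem}

\begin{proof}
By Lemmas~\ref{lem:marg} and~\ref{lem:scalar}(b), each child satisfies $-\sum_c\ln(1-u_i(c))\le\theta(2-\omega_i)$. Using $e^{1-x}\ge2-x$ and then $\lambda\le1$, we get
\[
e\theta Z=\sum_c\lambda(c)e^{1-\ell(c)}\ge2\sum_c\lambda(c)-\sum_c\ell(c)\ge2\theta(d+\gamma)-\theta\sum_i(2-\omega_i).
\]
The right-hand side equals $\theta(2\gamma+\sum_i\omega_i)$.
\end{proof}

\subsection{A color-dependent $L^2$ bound}

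\begin{lem}\label{lem:l2}
We have
\[
\sum_cp(c)\bigl(2-\psi(t(c))\bigr)g(c)^2\le\frac be\sum_i\En_i .
\]
\end{lem}

\begin{proof}
Let
\[
H(c)=\sum_iy_i(c),\qquad A(c)=\sum_iu_i(c)f(u_i(c))g_i(c)^2,
\]
so that $\sum_cA(c)=\theta\sum_i\En_i$. The function $f$ was chosen so that
\begin{equation}\label{eq:y}
y_i(c)^2=\frac{u_i(c)}{1-u_i(c)/2}\cdot u_i(c)f(u_i(c))g_i(c)^2 .
\end{equation}
Fix a color with $t(c)>0$. Since $\lambda(c)\le1$, we have $\ell(c)\le\ln(1/t(c))$. By Cauchy--Schwarz and Lemma~\ref{lem:scalar}(b),
\[
H(c)^2\le\ell(c)A(c)\le\psi(t(c))\cdot\frac{A(c)}{e\,t(c)}.
\]
The AM--GM inequality then gives
\begin{equation}\label{eq:amgm}
2|g(c)H(c)|\le\psi(t(c))\,g(c)^2+\frac{A(c)}{e\,t(c)}.
\end{equation}

By \eqref{eq:h}, the function $g+H$ is constant. As $g$ has mean zero under $p$, it follows that $\sum_cp(c)g(c)^2=-\sum_cp(c)g(c)H(c)$. Combining this with \eqref{eq:amgm} and $p(c)=b\,t(c)/\theta$, we obtain
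\begin{align*}
\sum_cp(c)\bigl(2-\psi(t(c))\bigr)g(c)^2
&=\sum_cp(c)\bigl(-2g(c)H(c)-\psi(t(c))g(c)^2\bigr)\\
&\le\sum_cp(c)\frac{A(c)}{e\,t(c)}\ \le\ \frac b{e\theta}\sum_cA(c)\ =\ \frac be\sum_i\En_i.\qedhere
\end{align*}
\end{proof}

\subsection{Proof of the contraction estimate}

\begin{proof}[Proof of Proposition~\ref{prop:contract}]
We have $\En_i\le M\omega_i$ for every child. So Lemmas~\ref{lem:weights} and~\ref{lem:l2} give
\begin{equation}\label{eq:key}
\sum_cp(c)\bigl(2-\psi(t(c))\bigr)g(c)^2\le\frac be\,(eZ-2\gamma)M=\Bigl(1-\frac{2\gamma b}e\Bigr)M.
\end{equation}
Since $\psi\le1$, the claim for the root follows.

Now let $v\ne r$, so that $b\le1/2$ and $\gamma\ge2$. By \eqref{eq:rec} and Lemma~\ref{lem:scalar}(c), the left-hand side of \eqref{eq:key} is at least $(1-\frac78b)\En_v$. Also $1-2\gamma b/e\ge0$ by Lemma~\ref{lem:weights}. Hence Lemma~\ref{lem:scalar}(d) gives
\[
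\frac{\En_v}{\omega_v}\le\frac{1-2\gamma b/e}{1-23b/16}\,M.
\]
Because $\frac4e-\frac{23}{16}>0.034>\frac1{30}$, we have
\[
\frac{2\gamma}e-\frac{23}{16}=\Bigl(\frac4e-\frac{23}{16}\Bigr)+\frac2e(\gamma-2)\ge\frac{\gamma-1}{30}.
\]
Since $0<1-23b/16\le1$, Lemma~\ref{lem:marg} now shows that
\[
\frac{1-2\gamma b/e}{1-23b/16}\le1-\frac{(\gamma-1)b}{30}\le1-\delta.\qedhere
\]
\end{proof}

\section{From contraction to correlation decay on trees}\label{sec:decay}

\subsection{Decay of influences}

\begin{prop}\label{prop:infl}
In the setting of Section~\ref{sec:infl}, suppose that $\Var_{p_w}(F_w)\le\eta^2$ for all $w\in S(r,K)$, where $\eta\ge0$. Then
\[
\Var_{p_r}(h_r)\le6\eta^2\rho^{2(K-1)}\qquad\text{and}\qquad\max_{a,a'\in[q]}|h_r(a)-h_r(a')|\le4\Delta\eta\,\rho^{K-1}.
\]
\end{prop}

\begin{proof}
At depth $K$ we have $\En_w/\omega_w\le6\eta^2$ by Lemma~\ref{lem:scalar}(a). Iterating Proposition~\ref{prop:contract} gives $\En_i/\omega_i\le6\eta^2\rho^{2(K-1)}$ for each child $i$ of the root. The root case of that proposition then gives the first bound.

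For the second, \eqref{eq:y} and $u_i\le1/2$ give $y_i(c)^2\le\frac23\theta\En_i\le4\eta^2\rho^{2(K-1)}$ for every color $c$. Substitute this in \eqref{eq:h}, which has at most $\Delta$ terms $y_i$.
\end{proof}

\subsection{Strong spatial mixing}

\begin{prop}\label{prop:fields}
Let $(T,\lambda)$ and $(T,\lambda')$ be admissible instances on a tree, with Gibbs distributions $\mu$ and $\mu'$. Suppose that $\lambda$ and $\lambda'$ agree on $B(r,K-1)$, where $K\ge1$. Then
\[
\tv{\mu_r-\mu'_r}\le\frac{\pi\sqrt6}2\rho^{K-1}\qquad\text{and}\qquad\mu'_r(c)\ge\exp\bigl(-4\pi\Delta\rho^{K-1}\bigr)\mu_r(c)\quad\text{for all }c.
\]
\end{prop}

\begin{proof}
Root the tree at $r$. For $w\in S(r,K)$, let $p_w$ and $p'_w$ be the subtree marginals in the two instances. Delete all vertices of depth greater than $K$. For $z\in[0,1]$, give each $w\in S(r,K)$ the field $\theta(s+1)p_w^z$, where
\[
p_w^z=(1-z)p_w+zp_w'.
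\]
This field takes values in $[0,1]$ by Lemma~\ref{lem:marg}, and its sum is $\theta(s+1)$. As $w$ is now a leaf, the instance is admissible. Let $\mu^z$ be its Gibbs distribution. It is continuous in $z$, and the tree recursion gives $\mu_r^0=\mu_r$ and $\mu_r^1=\mu'_r$.

For $0<z<1$, put $F_w=(p'_w-p_w)/p_w^z$ on the support of $p^z_w$, and $F_w=0$ elsewhere. Thus $F_w$ is the logarithmic derivative in $z$ of the field at $w$. It has mean zero under $p_w^z$, and
\[
\Var_{p_w^z}(F_w)\le\sum_{c:\,p_w^z(c)>0}\frac{\max\{p_w(c),p'_w(c)\}^2}{p_w^z(c)}\le\sum_c\Bigl(\frac{p_w(c)}{1-z}+\frac{p'_w(c)}z\Bigr)=\frac1{z(1-z)}.
\]

If $\lambda_r(c)=0$, then $\mu_r^z(c)=0$ for all $z$. Otherwise $\mu_r^z(c)>0$ for all $z\in[0,1]$, and differentiating the Gibbs weights gives
\[
\frac d{dz}\ln\mu_r^z(c)=h_r(c)-\E_{\mu^z_r}h_r .
\]
Here $h_r$ is formed from the functions $F_w$ in the instance with parameter $z$. By Proposition~\ref{prop:infl}, this derivative is at most $4\Delta\rho^{K-1}/\sqrt{z(1-z)}$ in absolute value. For $I\subseteq[q]$, the same proposition gives
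\[
\Bigl|\frac d{dz}\mu_r^z(I)\Bigr|=\bigl|\Cov_{\mu_r^z}(\ind_I,h_r)\bigr|\le\frac12\sqrt{\Var_{\mu_r^z}(h_r)}\le\frac{\sqrt6\,\rho^{K-1}}{2\sqrt{z(1-z)}}.
\]
Both claims follow from $\int_0^1dz/\sqrt{z(1-z)}=\pi$.
\end{proof}

\begin{thm}\label{thm:gen-tree}
Every admissible instance on a tree has SSM with constant $4$ and rate $e^{-\delta/2}$.
\end{thm}

\begin{proof}
Let $\tau,\tau'$ be pinnings of $\Lambda$ whose nearest disagreement is at distance $K$ from $r\notin\Lambda$. If $K\le2$, then $4e^{-\delta K/2}>1$ and there is nothing to prove. Otherwise, consider the component of $r$ in $T-\Lambda$. On it, the admissible fields $\lambda^\tau$ and $\lambda^{\tau'}$ agree up to distance $K-2$ from $r$. By Proposition~\ref{prop:fields},
\[
\tv{\mu_r^\tau-\mu_r^{\tau'}}\le\frac{\pi\sqrt6}2\rho^{K-2}\le3.85\,e^{1/30}e^{-\delta K/2}\le4e^{-\delta K/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}, and of Theorem~\ref{thm:potts} for trees]
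For the Potts model, including colorings, take $s=q/\theta-\Delta\ge1$. Then $\delta=(q-\theta\Delta)/(30q)$. For list colorings, take $\theta=s=1$. Now apply Theorem~\ref{thm:gen-tree}.
\end{proof}

\begin{rem}\label{rem:rate}
Let $\Delta\ge3$ and $q\ge\Delta+1$. Pin all leaves of the complete $(\Delta-1)$-ary tree of height $K$ to color $1$. Let $x_K$ be the ratio of the probabilities of colors $1$ and $2$ at the root. For $K\ge1$,
\[
x_{K+1}=\Bigl(\frac{q-1}{x_K+q-2}\Bigr)^{\Delta-1},\qquad x_1=0.
\]
Theorem~\ref{thm:tree} and symmetry give $x_K\to1$. The map is injective, so $x_K\ne1$ for all $K$, and its derivative at $1$ is $-\frac{\Delta-1}{q-1}$. Hence no SSM rate smaller than $\frac{\Delta-1}{q-1}$ is possible. For $q\le2\Delta$, this number is at least $\exp(-3(q-\Delta)/q)$.
\end{rem}

\section{Large-girth graphs}\label{sec:girth}

In this section $\Delta\ge3$. We set
\begin{equation}\label{eq:params}
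R=\lceil30\delta^{-1}\ln\Delta\rceil,\qquad L=\lceil4\delta^{-1}R\ln\Delta\rceil,\qquad\girth=2L+2=O(\delta^{-2}\log^2\Delta).
\end{equation}
All instances are admissible and live on graphs of girth at least $\girth$. In such a graph, every ball of radius $L$ induces a tree.

Sections~\ref{sec:sphere} and~\ref{sec:coupling} follow the reduction in \cite[Section~5]{CLMM23}. We give full proofs because we need arbitrary fields and a weighted distance.

\subsection{Influence on a sphere}\label{sec:sphere}

\begin{lem}\label{lem:sphere}
Let $\eps=1/(8R\ln\Delta)$. For every pinning $\tau:\Lambda\to[q]$, every $r\notin\Lambda$ and all $a,a'\in[q]$,
\[
\sum_{v\in S(r,R)\setminus\Lambda}\tv{\mu_v^{\tau,r\gets a}-\mu_v^{\tau,r\gets a'}}\le\eps .
\]
\end{lem}

\begin{proof}
In the instance pinned by $\tau$, replace the field at $r$ by the constant $1$, and let $\nu$ be the resulting Gibbs distribution. Every color has positive probability at $r$, and conditioning $\nu$ on $\sigma_r=a$ gives $\mu^{\tau,r\gets a}$.

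Let $\xi$ be the coloring of the unpinned vertices outside $B(r,L)$. Given $\xi$, we have an admissible instance on the forest $B(r,L)\setminus\Lambda$. Let $T$ be the component of $r$ in this forest. Changing $\xi$ affects only the fields at distance $L$ from $r$.

Put $\alpha=4\pi\Delta\rho^{L-1}$. Proposition~\ref{prop:fields} gives $\nu(\sigma_r=a\mid\xi)\ge e^{-\alpha}\nu(\sigma_r=a\mid\xi')$ for all $\xi,\xi'$ of positive probability. Averaging over $\xi'$ and applying Bayes' rule, we find
\[
\nu(\xi\mid\sigma_r=a)\ge e^{-\alpha}\nu(\xi).
\]
The same holds for $a'$. So the two conditional laws of $\xi$ can be coupled to agree with probability at least $e^{-\alpha}\ge1-\alpha$.

Choose sets $I_v\subseteq[q]$ such that the sum in the lemma equals $\E_\nu[F\mid\sigma_r=a]-\E_\nu[F\mid\sigma_r=a']$, where
\[
F=\sum_{v\in S(r,R)\setminus\Lambda}\ind\{\sigma_v\in I_v\}\in[0,\Delta^R].
\]
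Given $\xi$, the vertices outside $T$ are independent of $\sigma_r$. Proposition~\ref{prop:infl} with $\eta=1/2$ therefore gives
\[
\bigl|\E_\nu[F\mid\xi,\sigma_r=a]-\E_\nu[F\mid\xi,\sigma_r=a']\bigr|\le2\Delta\rho^{R-1}.
\]
Hence the sum in the lemma is at most $2\Delta\rho^{R-1}+\alpha\Delta^R$.

It remains to check the parameters. By \eqref{eq:params}, we have $\rho^{R-1}\le2\Delta^{-15}$, $\rho^{L-1}\le2\Delta^{-2R}$ and $R\ge900$. So the bound is at most $4\Delta^{-14}+8\pi\Delta^{1-R}\le5\Delta^{-14}$. Also $\delta^{-1}\le40\Delta$ and $\ln^2\Delta\le\Delta$, so $R\ln\Delta\le1201\Delta^2$. Since $40\cdot1201<3^{12}$, we get $5\Delta^{-14}\le\eps$.
\end{proof}

\subsection{A local coupling with exponential weights}\label{sec:coupling}

We may assume that $G$ is connected, since other components are independent and can be coupled identically. For distributions $\nu,\nu'$ on colorings of the same set $U\subseteq V$, define
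\[
W_r(\nu,\nu')=\min\ \E\sum_{v\in U}2^{\dist_G(r,v)/R}\,\ind\{X_v\ne Y_v\},
\]
where the minimum is over couplings $(X,Y)$ of $\nu$ and $\nu'$. This is a Wasserstein distance, so it obeys the triangle inequality. Moreover, $W_r\le2W_v$ whenever $\dist_G(r,v)=R$.

\begin{lem}\label{lem:coupling}
For every pinning $\tau:\Lambda\to[q]$, every $r\notin\Lambda$ and all $a,a'\in[q]$,
\[
W_r\bigl(\mu^{\tau,r\gets a},\mu^{\tau,r\gets a'}\bigr)\le5\Delta^R .
\]
\end{lem}

\begin{proof}
Fix the instance. Let $D_k$ be the maximum of the left-hand side over all $(\Lambda,\tau,r,a,a')$ with $|S(r,R)\setminus\Lambda|\le k$. Let $D=D_{\Delta^R}$, which is the unrestricted maximum. It is finite because $G$ is finite.

If all of $S(r,R)$ is pinned, the two distributions can be coupled to agree outside $B(r,R-1)$. Hence $D_0\le2\Delta^R$.

Suppose that $|S(r,R)\setminus\Lambda|=k\ge1$. By Lemma~\ref{lem:sphere}, there is a vertex $v$ in this set whose two marginals are within $\eps/k$ in total variation. Couple its colors optimally, obtaining $c$ and $c'$. For the remaining vertices, pass through $\mu^{\tau,r\gets a',v\gets c}$:
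\begin{align*}
W_r\bigl(\mu^{\tau,r\gets a,v\gets c},\mu^{\tau,r\gets a',v\gets c'}\bigr)
&\le D_{k-1}+2W_v\bigl(\mu^{\tau,r\gets a',v\gets c},\mu^{\tau,r\gets a',v\gets c'}\bigr)\\
&\le D_{k-1}+2D\,\ind\{c\ne c'\}.
\end{align*}
The vertex $v$ itself contributes $2\cdot\ind\{c\ne c'\}$. Therefore
\[
D_k\le D_{k-1}+\frac{2\eps}k(1+D).
\]
Since $\sum_{k\le\Delta^R}1/k\le1+R\ln\Delta\le2R\ln\Delta$, summing over $k$ gives $D\le2\Delta^R+\frac12(1+D)$. Thus $D\le4\Delta^R+1\le5\Delta^R$.
\end{proof}

\subsection{Strong spatial mixing by interpolation}

\begin{thm}\label{thm:gen-girth}
Every admissible instance on a graph of girth at least $\girth$ has SSM with constant $3\Delta^{R+2}$ and rate $2^{-1/R}$.
\end{thm}

\begin{proof}
Take two pinnings of $\Lambda$ whose nearest disagreement is at distance $K$ from $r\notin\Lambda$. We may assume $K\ge3$, as otherwise the bound exceeds $1$. Let $G'$ be the component of $r$ in $G-\Lambda$. From now on, distances and degrees refer to $G'$.

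The pinnings give two admissible families of fields $\lambda,\lambda'$ on $G'$. Deleting vertices cannot decrease distances, so these fields agree on $B(r,K-2)$. Scale them so that $\lambda_w$ and $\lambda'_w$ both have sum $\theta(\deg(w)+s)$ for every $w$. They still agree on $B(r,K-2)$.

Let $\mu^z$ be the Gibbs distribution of the admissible fields $\lambda^z=(1-z)\lambda+z\lambda'$. For $0<z<1$, put $F_w=(\lambda'_w-\lambda_w)/\lambda_w^z$ on the support of $\lambda_w^z$. For $I\subseteq[q]$,
\[
\frac d{dz}\mu_r^z(I)=\sum_{w:\ \dist(r,w)\ge K-1}\Cov_{\mu^z}\bigl(\ind_I(\sigma_r),F_w(\sigma_w)\bigr).
\]
Since $w\ne r$, we may replace $F_w(\sigma_w)$ by its conditional expectation given all the other colors. This conditional expectation is
\[
\Phi_w=\frac{Q'_w-Q_w}{(1-z)Q_w+zQ'_w},\qquad\text{where}\quad Q_w=\sum_c\lambda_w(c)\prod_{v\sim w}\bigl(1-\theta\ind\{\sigma_v=c\}\bigr),
\]
and $Q'_w$ is defined in the same way from $\lambda'$. Both $Q_w$ and $Q'_w$ lie in $[\theta s,\theta(\Delta+s)]$, so $|\Phi_w|\le\Delta/s\le\Delta$. Moreover, $\Phi_w$ depends only on the colors of the neighbors of $w$.

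Let $\Phi$ be the sum of $\Phi_w$ over all $w$ with $\dist(r,w)\ge K-1$. Then $\Phi$ depends only on vertices at distance at least $K-2\ge1$ from $r$. Recoloring one vertex changes it by at most $2\Delta^2$. Apply Lemma~\ref{lem:coupling} to $(G',\lambda^z)$. For any two colors $a,a'$ of positive probability at $r$, it gives
\[
\bigl|\E_{\mu^z}[\Phi\mid\sigma_r=a]-\E_{\mu^z}[\Phi\mid\sigma_r=a']\bigr|\le2\Delta^2\cdot2^{-(K-2)/R}\cdot5\Delta^R.
\]
The covariance of $\ind_I(\sigma_r)$ with $\Phi$ is at most a quarter of this bound in absolute value. Integrating over $z$ and using $R\ge900$,
\[
|\mu_r^1(I)-\mu_r^0(I)|\le\tfrac52\Delta^{R+2}\,2^{-(K-2)/R}\le3\Delta^{R+2}\,2^{-K/R}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:girth}, and of SSM on large-girth graphs in Theorem~\ref{thm:potts}]
All these models are admissible with $s=1$. For this slack, $\delta=1/(30(\Delta+1))$. So $R$ depends only on $\Delta$, and $\girth\le C_0\Delta^2\log^2\Delta$ for an absolute constant $C_0$. Apply Theorem~\ref{thm:gen-girth}.
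\end{proof}

\subsection{Counting and sampling}

We use two known theorems, which we state for the antiferromagnetic Potts model with fixed $q$ and $\beta\in[0,1)$, on graphs of maximum degree at most a fixed $\Delta\ge3$. Call $\mu$ \emph{$m$-marginally bounded} if every nonzero probability $\mu_v^\tau(c)$ is at least $m$.

\begin{thm}[{\cite[Theorem~4]{CFGZZ24}}]\label{thm:cfgzz}
Fix $m,C>0$. The partition function has an FPTAS on the class of graphs for which the following hold:
\begin{enumerate}
\item[(i)] every pinned instance has positive partition function;
\item[(ii)] $\mu$ is $m$-marginally bounded;
\item[(iii)] whenever two pinnings $\tau,\tau'$ of the same set differ at exactly one vertex, $\mu^\tau$ and $\mu^{\tau'}$ have a coupling with expected Hamming distance at most $C$.
\end{enumerate}
Here pinnings of probability zero are included.
\end{thm}

The \emph{influence matrix} $\Psi^\tau$ is indexed by the vertex--color pairs that have positive probability under $\mu^\tau$. Its entries are
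\[
\Psi^\tau\bigl((r,a),(v,c)\bigr)=\mu_v^{\tau,r\gets a}(c)-\mu_v^\tau(c)\quad\text{for }v\ne r,
\]
and zero for $v=r$.

\begin{thm}[\cite{CLV21,BCCPSV22}]\label{thm:clv}
Fix $m,C>0$, and suppose that $\mu$ is $m$-marginally bounded. Suppose also that for every pinning $\tau$ of positive probability, the Glauber dynamics for $\mu^\tau$ is irreducible and the largest eigenvalue of $\Psi^\tau$ is at most $C$. Then the Glauber dynamics for $\mu$ mixes in $O(n\log n)$ steps.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:alg} and of the rest of Theorem~\ref{thm:potts}]
Take $s=1$. Condition (i) was checked in Section~\ref{sec:prelim}. The weights in $W_r$ are at least $1$, so Lemma~\ref{lem:coupling} gives (iii) with $C=5\Delta^R+1$, counting the pinned disagreement.

For (ii), condition further on all unpinned vertices outside $B(v,1)$. This leaves an admissible instance on a star centered at $v$, and does not change the field $\lambda_v^\tau$. By \eqref{eq:rec} and Lemma~\ref{lem:marg}, color $c$ then has probability at least $2^{-\Delta}\lambda_v^\tau(c)/q$. Averaging gives the same bound for $\mu_v^\tau(c)$. If $\beta=0$, then $\lambda_v^\tau(c)\in\{0,1\}$, and if $\beta>0$, then $\lambda_v^\tau(c)\ge\beta^\Delta$. So (ii) holds, and Theorem~\ref{thm:cfgzz} gives the FPTAS.

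Next, $\mu_v^\tau$ is an average of the laws $\mu_v^{\tau,r\gets a'}$, with weights that do not depend on $v$. So every absolute row sum of $\Psi^\tau$ is at most
\[
2\max_{r,a,a'}\sum_{v\notin\Lambda\cup\{r\}}\tv{\mu_v^{\tau,r\gets a}-\mu_v^{\tau,r\gets a'}}\le10\Delta^R,
\]
by Lemma~\ref{lem:coupling}. This bounds the largest eigenvalue.

Irreducibility is clear when $\beta>0$. When $\beta=0$ and $q\ge\Delta+2$, move to any target coloring by fixing the unpinned vertices one at a time. Before giving a vertex its target color, move each conflicting neighbor to another available color. Such a color exists since $q\ge\Delta+2$. A conflicting neighbor is neither pinned nor already fixed, because the target coloring is proper. Theorem~\ref{thm:clv} now applies.
\end{proof}

\section{Conclusion and open problems}\label{sec:conclusion}

On trees and on graphs of large girth, SSM for colorings holds exactly from $\Delta+1$ colors on. On graphs of large girth, the Glauber dynamics mixes rapidly exactly from $\Delta+2$ colors on. We leave two questions open.

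The first concerns the Potts model at positive temperature. We do not prove SSM in the window $(1-\beta)\Delta<q<(1-\beta)(\Delta+1)$, which corresponds to slack $0<s<1$. There Lemma~\ref{lem:marg} no longer gives $b_v\le1/2$, and the gain $2\gamma_v/e$ can fall below $23/16$.

The second is to weaken the girth assumption. By \eqref{eq:params}, girth $O_\eps(\log^2\Delta)$ is enough when $q\ge(1+\eps)\Delta$, but at $q=\Delta+1$ we need $O(\Delta^2\log^2\Delta)$. Does an absolute constant suffice at the threshold?

\appendix

\section{Proofs of the scalar inequalities}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:scalar}]
(a) The function $f(x)=\frac1{1-x}+\frac{x}{2(1-x)^2}$ is increasing, with $f(0)=1$ and $f(1/2)=3$. The function $\omega$ is decreasing, with $\omega(0)=1$ and $\omega(1/2)=1/2$. The function $\psi$ is nonnegative on $(0,1]$ and attains its maximum $1$ at $t=1/e$.

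\medskip
(b) Compare power series term by term, using $2^{1-k}\le1/k\le1/2$ for $k\ge2$:
\[
\frac x{1-x/2}=\sum_{k\ge1}\frac{x^k}{2^{k-1}}\le\sum_{k\ge1}\frac{x^k}k\le x+\frac{x^2}{2(1-x)}\le x\Bigl(1+\frac b{2(1-b)}\Bigr).
\]

(c) Since $(1-x)^2-(1-\frac x2)(1-\frac{3x}2)=\frac{x^2}4\ge0$, we have $1/f(x)\ge1-\frac32x$.

Let $\varphi(t)=1-\psi(t)=1+et\ln t\ge0$. The convex function $\varphi(t)-\frac94t$ has its minimum at $t=e^{9/(4e)-1}$, where it equals $1-e^{9/(4e)}$. As $e^{9/(4e)}<e^{0.83}<2.3<\frac{37}{16}$, we get
\[
\varphi(t)\ge\frac94t-\frac{21}{16}=\frac94\Bigl(t-\frac7{12}\Bigr).
\]
Since $2b\le1$, it follows that $\varphi(t)\ge2b\,\varphi(t)\ge\frac92b\,(t-\frac7{12})$. Using also $f(bt)\le3$,
\[
\frac{2-\psi(t)}{f(bt)}=\frac1{f(bt)}+\frac{\varphi(t)}{f(bt)}\ge1-\frac32bt+\frac32b\Bigl(t-\frac7{12}\Bigr)=1-\frac78b.
\]

(d) We have $(1-b)\omega(b)=1-\frac32b$ and $\omega(b)\ge\frac12$. Hence
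\[
\Bigl(1-\frac78b\Bigr)\omega(b)=(1-b)\omega(b)+\frac b8\,\omega(b)\ge1-\frac32b+\frac b{16}=1-\frac{23}{16}b.\qedhere
\]
\end{proof}

\end{document}
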